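# Infinitely many supersingular primes for real points of Shimura curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Elkies's theorem on the infinitude of supersingular primes from the $j$-line to all Shimura curves, of any genus and over any totally real field, with no local hypotheses. In particular, infinitely many supersingular primes exist for every $\mathbb Q$-curve. They also exist for every abelian surface with potential quaternionic multiplication, every abelian fourfold of Mumford type and every K3 surface of Picard number 19 defined over a number field with a real place. We also prove that an elliptic curve over an arbitrary number field has infinitely many supersingular primes once it has one that is unramified of degree one and prime to 6.

## 1. Introduction

### Known results

Every elliptic curve over a number field is conjectured to have infinitely many supersingular primes. The same is expected for abelian varieties parametrized by a Shimura curve, with "basic" in place of "supersingular" where necessary; see [Ch1, §1.3]. The known cases are as follows.

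- Elkies [E1, E2] treated elliptic curves over fields with a real place. He also treated curves for which the norm of $j-1728$ contains a prime $\equiv1\pmod 4$ to an odd power.
- Jao [J] treated rational points of $X_0(p)/w_p$ for $p=3,5,7,11,13,19$ that are not supersingular at $p$.
- For abelian surfaces with quaternionic multiplication there are results for discriminants 21 and 33 (Sadykov [Sa]) and for discriminant 6 (Jao's thesis, Baba–Granath [BG], Chen [Ch2]). The last of these allows any field of moduli with a real place, under conditions at 2 and 3.
- Li, Mantovan, Pries and Tang [LMPT] treated certain Jacobians in the family $y^5=x(x-1)(x-t)$, under conditions at $5$ and $\infty$.
- Chen [Ch1] treated certain genus-zero Shimura curves with everywhere good reduction. These include families of Mumford fourfolds for eight cubic fields.

In all these cases the moduli curve is $\mathbb P^1$. Charles's method [Cha] produces infinitely many congruences with CM points, but does not separate ordinary congruences from supersingular ones.

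### New results

Fix $\overline{\mathbb Q}\subset\mathbb C$. Let $A/\overline{\mathbb Q}$ be an abelian variety with Mumford–Tate group $M$. We say that $A$ is *of Shimura-curve type* if
$$M^{\rm ad}\simeq \operatorname{Res}_{F/\mathbb Q}\mathrm{PGL}_1(B),$$
where $F$ is totally real and $B/F$ is a quaternion algebra split at exactly one real place.

Let $\mu_Z$ be the central component of the Hodge cocharacter, a fractional cocharacter of the centre of $M$. We call $A$ *basic* at a finite place $\mathfrak P$ of $\overline{\mathbb Q}$ if it has good reduction there and its Newton slopes are the weights on $H_1(A)$ of the average of $\mu_Z$ over the decomposition group of $\mathfrak P$. This is the Newton polygon of Kottwitz's basic class. If the centre of $M$ is $\mathbb G_m$, basic means supersingular.

**Theorem A.** *Let $A/\overline{\mathbb Q}$ be of Shimura-curve type and isogenous to its complex conjugate. Then $A$ is basic at places above infinitely many rational primes.*

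The isogeny hypothesis holds, for a suitable embedding, whenever the field of moduli of $A$ has a real place.

**Corollary B.** *Each of the following has infinitely many supersingular primes:*

1. *an elliptic curve over $\overline{\mathbb Q}$ isogenous to its complex conjugate, and in particular any $\mathbb Q$-curve;*
2. *an abelian surface over a number field with a real place whose geometric endomorphism algebra is a quaternion algebra over $\mathbb Q$;*
3. *an abelian fourfold with Mumford–Tate group of Mumford's type [Mu], over a number field with a real place;*
4. *a K3 surface of geometric Picard number 19 over a number field with a real place.*

*Moreover:*

5. *If $\sum a_nq^n$ is a newform of weight 2, level $N$ and character $\varepsilon$, and $a_p^2/\varepsilon(p)\in\mathbb Q$ for all $p\nmid N$, then $a_p=0$ for infinitely many $p$.*
6. *Let $m\in\{5,7\}$ and $t\in\overline{\mathbb Q}\setminus\{0,1\}$, with $(t^2-t+1)^3/t^2(t-1)^2$ real. If the Jacobian of $y^m=x(x-1)(x-t)$ is not of CM type, it has infinitely many basic primes.*

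Part 5 answers the question in [KMRX, §1.4] when the stable trace field is $\mathbb Q$. Our second theorem needs no archimedean hypothesis.

**Theorem C.** *Let $E$ be a non-CM elliptic curve over any number field $k$. Suppose $E$ has good supersingular reduction at one prime $\mathfrak p$ with $k_{\mathfrak p}=\mathbb Q_p$ and $p\ge5$. Then $j(E)$ is supersingular modulo infinitely many degree-one primes of $\mathbb Q(j(E))$. In particular, $E$ has infinitely many supersingular primes.*

For example, $j=1728+9i$ reduces to the supersingular invariant $5$ modulo $(13,i-5)$, so Theorem C applies. Neither of Elkies's criteria holds for this $j$. Theorem A does not apply either, since $j$ is ordinary at the conjugate prime. The conjecture for all elliptic curves over totally imaginary fields remains open.

### Method

Our setting is close to that of Bruin, Flynn, González and Rotger [BFGR]. A quaternionic abelian surface of $\mathrm{GL}_2$-type over $\mathbb Q$ gives no rational point on the usual Shimura curve, which has no real points. It does give a rational point on an Atkin–Lehner quotient, and the descent is governed by a presentation $B\simeq(-\delta,m)$. They use this to study endomorphism algebras.

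Here we descend to such a quotient, and use presentations $B\simeq(d,-\kappa)$ to control which real geodesics carry CM points. As in Elkies's work, quadratic reciprocity then forces congruences with CM points at inert primes. Two further ideas remove the restrictions of earlier work.

- We choose CM points whose residue fields make all Hilbert symbols at bad places trivial. No analysis of bad fibres is needed.
- We replace class polynomials by functions obtained from the Mordell–Weil theorem and Weil reciprocity. We evaluate them along a Hecke orbit instead of at a single point.

## 2. Shimura curves

Embed $F$ in $\mathbb R$ by the place $\tau$ at which $B$ splits. Signs refer to this embedding unless stated otherwise. Put $G=\operatorname{Res}_{F/\mathbb Q}\mathrm{PGL}_1(B)$, so that $G(\mathbb Q)=B^\times/F^\times$ acts on $\mathcal H=\mathbb C\setminus\mathbb R$.

For compact open $U\subset G(\mathbb A_f)$, let $X_U/F$ be the smooth compactification of the canonical model of
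$$G(\mathbb Q)\backslash\big(\mathcal H\times G(\mathbb A_f)/U\big).$$
Cusps occur only if $B=M_2(\mathbb Q)$. The inverse limit of these sets is $G(\mathbb Q)\backslash(\mathcal H\times G(\mathbb A_f))$. A point of the limit is *algebraic* if its images at finite level are.

Let $K/F$ be a totally imaginary quadratic extension. A point $w\in\mathcal H$, or a point $[w,g]$, is a *$K$-CM point* if the stabilizer of $w$ in $B^\times$ is the multiplicative group of a subfield $F$-isomorphic to $K$. A point of $\mathcal H$ that is not CM has trivial stabilizer in $G(\mathbb Q)$.

We use the following standard facts.

- **(S1)** $X_U$ is connected over $F$, though perhaps not geometrically connected. The transition maps and the right action of $G(\mathbb A_f)$ are defined over $F$ ([D2], [Ca, §1]).
- **(S2)** Complex conjugation acts by $[w,g]\mapsto[\bar w,g]$ ([Sh], [MS]).
- **(S3)** If $K\subset B$ fixes $w$, then $[w,g]$ is defined over $K^{\rm ab}$. With a suitable normalization, the Artin symbol of a finite idele $a$ of $K$ sends $[w,g]$ to $[w,ag]$ ([D2]).

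In particular, $\operatorname{Gal}(\overline{\mathbb Q}/F)$ preserves the set of $K$-CM points.

Fix a smooth projective model of $X_U$ over some $\mathcal O_F[1/N]$. Two closed points *meet at $v$* if their closures intersect above the prime $v$. Changing the model affects only finitely many $v$. Let $\widehat B^1$ be the group of finite ideles of $B$ of reduced norm one.

**Theorem 2.1.** *Let $h\in\mathcal H$ be a non-CM point such that $[h,1]$ is algebraic and $\bar h\in G(\mathbb Q)h$. Then there exist $U$ and $K$ with the following property. For infinitely many primes $v$ of $F$ inert in $K$, some point $[h,g]$ of $X_U$ with $g\in\widehat B^1$ meets some $K$-CM point at $v$.*

## 3. Proof of Theorem 2.1

### 3.1. Descent

Put $\tilde x=[h,1]$ at infinite level. The group $G(\mathbb A_f)$ acts freely on the orbit of $\tilde x$. Let $H\subset\operatorname{Gal}(\overline{\mathbb Q}/F)$ be the stabilizer of this orbit. By (S1), the rule $\sigma\tilde x=\tilde x\rho(\sigma)$ defines a homomorphism $\rho:H\to G(\mathbb A_f)$.

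For any compact open $U_0$, the stabilizer of the image of $\tilde x$ in $X_{U_0}$ is open, lies in $H$, and is mapped by $\rho$ into $U_0$. Hence $H$ is open and $\rho$ is continuous. The compact group $\rho(H)$ lies in a compact open subgroup $U$, which we now fix. Put $X=X_U$. This is an adelic form of the passage to Atkin–Lehner quotients in [BFGR] and [E3].

Let $\mathbf x$ be the closed point of $X$ below $\tilde x$. Let $\Omega$ be the set of closed points below the $\tilde xg$ with $g\in\widehat B^1$. Since $H$ fixes the image of $\tilde x$ in $X$, we have:

> **(∗)** If $[h',g']$ and $[h'',g'']$ are geometric points of $\mathbf x$ with $h''\in G(\mathbb Q)h'$, then they are equal.

By (S2) and the hypothesis, complex conjugation lies in $H$. So $\mathbf x$ has a real point. Let $x_i=[h_i,g_i]$, for $1\le i\le r$, be all its real points over $\tau$.

### 3.2. Real geodesics and the choice of $K$

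By (S2) there is $\delta_i\in B^\times$ with
$$\delta_ih_i=\bar h_i,\qquad \delta_ig_iU=g_iU.$$
The element $\delta_i^2$ fixes the non-CM point $h_i$, so $\delta_i^2=d_i\in F^\times$ and $\delta_i$ has trace zero. Since $\delta_i$ exchanges the two half planes, $d_i>0$. At the other real places $B$ is ramified, so $d_i$ is negative there. Put $L_i=F[\delta_i]$.

Choose a real Möbius coordinate $u_i$ on $\mathcal H$ in which $\delta_i$ acts by $u\mapsto-u$ and $u_i(h_i)=\sqrt{-1}$. For $t\in\mathbb R^\times$ put
$$w_i(t)=u_i^{-1}(t\sqrt{-1}),\qquad \pi_i(t)=[w_i(t),g_i].$$
Then $\pi_i(t)=\pi_i(-t)\in X(\mathbb R)$ and $\pi_i(1)=x_i$. An element $\alpha\in L_i^\times$ acts on the points $w_i(t)$ by multiplying $t$ by the ratio of its two real eigenvalues.

In the coordinate $u_i$, the real trace-zero matrices fixing $t\sqrt{-1}$ are the multiples of the antidiagonal matrix inducing $u\mapsto-t^2/u$. This gives:

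> **(∗∗)** Let $\xi\in B$ satisfy $\xi^2=-\kappa$ with $\kappa\in F$ and $\kappa>0$. Then $\xi$ fixes some $w_i(t)$ if and only if $\xi\delta_i=-\delta_i\xi$. In that case $B\simeq(d_i,-\kappa)_F$.

Number the $x_i$ so that $d_1$ is a square in $F$ if any $d_i$ is. Put $d=d_1$, $L=L_1$ and
$$I=\{i:\ d_i\in dF^{\times2}\}.$$
For $i\in I$, rescale $\delta_i$ so that $d_i=d$, and identify $L_i$ with $L$ by $\delta_i\mapsto\delta_1$.

For $i\notin I$, neither $d_i$ nor $d_i/d$ is a square. By Chebotarev's theorem there is an odd prime $v_i$ at which $d$ is a square unit and $d_i$ is a nonsquare unit.

Take $\xi_0\in B^\times$ anticommuting with $\delta_1$. For $\beta\in L^\times$, the element $\xi=\beta\xi_0$ also anticommutes with $\delta_1$, and $\xi^2=N_{L/F}(\beta)\xi_0^2$. The algebra $L$ splits at $\tau$ and at each $v_i$. By weak approximation we can therefore choose $\beta$ so that $\kappa=-\xi^2$ is positive at $\tau$ and has odd valuation at each $v_i$. As a reduced norm, $\kappa$ is also positive at the other real places. Set
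$$K=F(\xi)\simeq F(\sqrt{-\kappa}).$$

For $i\notin I$, the algebra $B\simeq(d,-\kappa)$ splits at $v_i$ and $(d_i,-\kappa)$ does not. So (∗∗) gives
$$\pi_i(t)\text{ is never a }K\text{-CM point when }i\notin I.\tag{1}$$

**Assume from now on that Theorem 2.1 fails for this $U$ and $K$.** Choose a finite set $S$ of finite primes of $F$, containing those above 2, with the following properties.

- $X$ has a smooth projective model over $\mathcal O_{F,S}$.
- For $v\notin S$, the elements $d,\kappa$ are units at $v$ and $B$ splits at $v$. Moreover $U=U^v\times U_v$, where $U_v$ is the stabilizer of a vertex $o_v$ in the tree of $\mathrm{PGL}_2(F_v)$.
- For $v\notin S$ inert in $K$, no point of $\Omega$ meets a $K$-CM point at $v$.

### 3.3. Admissible CM points

By Dirichlet's theorem for ray classes, there is a principal prime ideal $\mathfrak r=(\varpi)\notin S$ such that $\varpi$ is a square in $F_v$ for all $v\in S$, is negative at $\tau$, and is positive at the other real places.

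The Hilbert symbol $(d,\varpi)_v$ is trivial for every $v\ne\mathfrak r$. By reciprocity it is trivial at $\mathfrak r$ too, so $L$ splits at $\mathfrak r$.

Put $F'=F(\sqrt{-\kappa\varpi})\subset\mathbb R$. This extension is ramified at $\mathfrak r$, and
$$F'\otimes_F F_v\simeq K\otimes_F F_v\quad\text{for all }v\in S\text{ and all real }v\ne\tau.\tag{2}$$
Call a closed $K$-CM point of $X$ *admissible* if its residue field contains a copy of $F'$.

**Lemma 3.1.** *Infinitely many admissible points have a geometric point of the form $\pi_1(t)$.*

*Proof.* Let $w=w_1(t_*)$ be fixed by $\xi$. For $\beta\in L^\times$, the point
$$z=[\beta w,g_1]=[w,\beta^{-1}g_1]$$
is a $K$-CM point of the form $\pi_1(t)$. Impose the condition that $\xi$ does not fix the vertex $\beta^{-1}g_{1,\mathfrak r}o_{\mathfrak r}$.

This is an open condition on $\beta\in L_{\mathfrak r}^\times$. It is nonempty: the split torus $L_{\mathfrak r}^\times$ moves any vertex arbitrarily far towards one end of its apartment, and $\xi$ exchanges the two ends. By weak approximation, the resulting parameters $t$ are dense in $\mathbb R^\times$. They give infinitely many points $z$, and we show that each is admissible.

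Let $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/K)$ fix $z$. By (S3), $\sigma|_{K^{\rm ab}}$ is the Artin symbol of a finite idele $a$ whose image in $G(\mathbb A_f)$ lies in $\beta^{-1}g_1Ug_1^{-1}\beta$. We have
$$\sigma(\sqrt\varpi)/\sqrt\varpi=\prod_{v\nmid\infty}(N_{K/F}a_v,\varpi)_v.$$
Every factor is 1, for the following reasons.

- If $v\in S$, then $\varpi$ is a square in $F_v$.
- If $v\notin S\cup\{\mathfrak r\}$, then $K/F$ is unramified at $v$ and $a_v$ lies in a compact subgroup of $K_v^\times/F_v^\times$. So its norm has even valuation.
- At $\mathfrak r$, a scalar multiple of $a_{\mathfrak r}$ is an automorphism of a lattice that is not stable under $\xi$. It is therefore a unit of the order $\mathcal O_{F,\mathfrak r}+\mathfrak r\mathcal O_{K,\mathfrak r}$, and its norm is a square.

Thus $\sqrt\varpi\in K(z)$. Since $z$ is real, $F'\subset K(z)\cap\mathbb R=F(z)$. ∎

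### 3.4. Reciprocity

For $\phi\in F(X)^\times$ and a divisor $D=\sum n_yy$ disjoint from $\operatorname{div}\phi$, write
$$\phi(D)=\prod_yN_{F(y)/F}(\phi(y))^{n_y}\in F^\times.$$

**Lemma 3.2.** *If $z$ is admissible and $\operatorname{div}\phi$ is supported on $\Omega$, then $a=N_{F(z)/F}\,\phi(z)$ is positive.*

*Proof.* By Hilbert reciprocity it suffices to show that $(a,-\kappa)_v=1$ for every $v\neq\tau$. This is clear if $v$ splits in $K$. Since $a$ is a norm from $F'$, it also holds at the places in (2).

It remains to show that $v(a)$ is even for each inert $v\notin S$. Let $F_X$ be the field of constants of $X$. Since the model is smooth and proper, $F_X/F$ is unramified outside $S$. The fibre above $v$ is reduced, and its irreducible components correspond to the primes of $F_X$ above $v$.

We can therefore choose $c\in F_X^\times$ so that the divisor of $\phi/c$ on the model has no vertical component above $v$. By the choice of $S$, its horizontal components do not meet $z$ at $v$. So $(\phi/c)(z)$ is a unit above $v$, and
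$$v(a)=[F(z):F_X]\cdot v(N_{F_X/F}\,c).$$
The field $F'$ is ramified at $\mathfrak r$, so it is not contained in $F_X$. Hence $[F(z):F_X]$ is even. ∎

**Lemma 3.3.** *There are $f\in F(X)^\times$ and $t_0>0$ such that:*

- *$\operatorname{div}f$ is supported on $K$-CM points;*
- *$f(D)>0$ for every divisor $D$ supported on $\Omega$;*
- *$f(\pi_1(t))$ changes sign at $t=t_0$.*

*Proof.* By the Mordell–Weil theorem, $\operatorname{Pic}X$ is finitely generated, say by $\nu$ elements. Every subgroup is then generated by $\nu$ elements too. Choose $n=2\nu+1$ distinct closed points $z_1,\dots,z_n$ as in Lemma 3.1, avoiding the finitely many branch points of the complex uniformization.

Let $\mathcal F$ be the group of functions whose divisors are supported on the $z_j$. The quotient $\mathbb Z^n/\operatorname{div}\mathcal F$ embeds in $\operatorname{Pic}X$. So the image of $\mathcal F$ in $(\mathbb Z/2)^n$ has dimension at least $n-\nu$.

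For $f\in\mathcal F$, consider the character $\chi_f(D)=\operatorname{sgn}f(D)$ on divisors supported on $\Omega$. If $D=\operatorname{div}\phi$, then Weil reciprocity and Lemma 3.2 give
$$f(D)=\phi(\operatorname{div}f)>0.$$
Thus all the $\chi_f$ factor through one fixed subgroup of $\operatorname{Pic}X$, and the kernel of $f\mapsto\chi_f$ has index at most $2^\nu$ in $\mathcal F$.

The image of this kernel in $(\mathbb Z/2)^n$ has dimension at least $n-2\nu=1$. So some $f$ in the kernel has odd order at some $z_j$. Let $\pi_1(t_0)$, with $t_0>0$, be a geometric point of $z_j$. The uniformization is unramified there, so $f\circ\pi_1$ has odd order at $t_0$. ∎

For $t>0$ outside a discrete set, define
$$s(t)=\prod_{i\in I}\operatorname{sgn}\big(f(\pi_i(t))\,f(\pi_i(t^{-1}))\big).$$
We will show that $s$ changes sign at $t_0$, and also that it is constant on a dense set.

### 3.5. The sign change does not cancel

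**Lemma 3.4.** *The function $s$ changes sign at $t_0$.*

*Proof.* Suppose $\pi_i(t_0^e)$ is a $K$-CM point, where $i\in I$ and $e=\pm1$. It suffices to show that $(i,e)=(1,1)$, because then no other factor of $s$ has a zero or pole at $t_0$.

Let $\xi',\xi''\in B$ have square $-\kappa$ and fix $w_1(t_0)$ and $w_i(t_0^e)$ respectively. By (∗∗), both $(\delta_1,\xi')$ and $(\delta_i,\xi'')$ are standard generators of $(d,-\kappa)_F$. By the Skolem–Noether theorem, some $\gamma\in B^\times$ conjugates the first pair to the second.

The Möbius map $u_i\gamma u_1^{-1}$ commutes with $u\mapsto-u$, so it has the form $u\mapsto au^{\pm1}$ with $a\in\mathbb R^\times$. It sends $\{\pm t_0\sqrt{-1}\}$ to $\{\pm t_0^e\sqrt{-1}\}$.

Replacing $\gamma$ by $\gamma\xi'$ preserves these two properties and changes the sign of the exponent. So we may assume the map is $u\mapsto au^e$, and then $a=\pm1$. Replacing $\gamma$ by $\gamma\delta_1$ if necessary, we may also assume it fixes $\sqrt{-1}$. This means $\gamma h_1=h_i$.

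By (∗), $i=1$. Now $\gamma$ fixes the non-CM point $h_1$, so it is a scalar. Hence $e=1$. ∎

### 3.6. Hecke translates

Choose a prime $\mathfrak q\notin S$ at which every $d_i$ is a square unit and every $g_{i,\mathfrak q}$ lies in $U_{\mathfrak q}$. We may take $g_{i,\mathfrak q}=1$.

Over $F_{\mathfrak q}$, the element $\delta_i$ is conjugate to a multiple of $\operatorname{diag}(1,-1)$. Since $\mathfrak q$ is odd, its fixed vertices are exactly those of the apartment of $L_{i,\mathfrak q}^\times$. This apartment contains $o=o_{\mathfrak q}$.

There are an even integer $m>0$ and elements $\alpha_i\in L_i^\times$ such that $\alpha_i$ translates this apartment by $m$ and lies in $g_iU^{\mathfrak q}g_i^{-1}$ away from $\mathfrak q$. To construct them, proceed as follows.

- If $L_i$ is a field, start with a generator of a power of one prime above $\mathfrak q$.
- If $L_i$ is split, then $F=\mathbb Q$. Start with $(q,1)$, where $\mathfrak q=(q)$.

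These elements are units away from $\mathfrak q$, so suitable powers have the required properties. For $i\in I$ we take all $\alpha_i$ equal to one element $\alpha\in L$. After squaring, the ratio $\lambda_i$ of the real eigenvalues of $\alpha_i$ is positive. Put $\lambda=\lambda_1$. Then $\lambda_i=\lambda^{\pm1}$ for $i\in I$.

Let $T_n$ be the Hecke correspondence
$$[w,g]\longmapsto\sum_a[w,ga],$$
where $a\in\mathrm{PGL}_2(F_{\mathfrak q})/U_{\mathfrak q}$ runs over the vertices at distance $n$ from $o$. It is defined over $F$. Vertices at even distance from $o$ are $\mathrm{SL}_2(F_{\mathfrak q})$-translates of $o$. So $T_{mn}\mathbf x$ is supported on $\Omega$, and
$$f(T_{mn}\mathbf x)>0\qquad(n\ge1).$$

We now compute this sign directly. The nonreal geometric points of $\mathbf x$ come in conjugate pairs, and each pair contributes a positive factor.

For the real point $x_i$, the conjugate of $[h_i,g_ia]$ is
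$$[\delta_ih_i,g_ia]=[h_i,g_i(\delta_i)_{\mathfrak q}a].$$
Thus the vertices moved by $\delta_i$ also contribute positive factors in pairs. Exactly two vertices at distance $mn$ are fixed, namely $\alpha_i^{\pm n}o$. They give the points
$$[h_i,\alpha_i^{\pm n}g_i]=[\alpha_i^{\mp n}h_i,g_i],$$
which are $\pi_i(\lambda_i^n)$ and $\pi_i(\lambda_i^{-n})$.

For $i\notin I$, the function $f\circ\pi_i$ has constant sign by (1). We conclude that
$$s(\lambda^n)=1\quad\text{for all }n\in\mathbb Z,\tag{3}$$
where the cases $n\le0$ follow from $s(t^{-1})=s(t)$ and $s(1)=1$.

**Case 1: $L$ is a field.** It has two real places and $[F:\mathbb Q]-1$ complex places, so its unit rank exceeds that of $F$. Choose a unit $\epsilon$ of $L$ no positive power of which lies in $F$. After taking a power, $\epsilon\in g_iUg_i^{-1}$ for all $i\in I$, and the ratio $\eta\ne1$ of its two real images is positive.

Then $\pi_i(\eta t)=\pi_i(t)$ for $i\in I$, so $s(\eta t)=s(t)$. The algebraic number $\eta$ is a unit, whereas $\lambda$ has nonzero valuation above $\mathfrak q$. Hence $\lambda^{\mathbb Z}\eta^{\mathbb Z}$ is dense in $\mathbb R_{>0}$. By (3), $s=1$ on this dense set. This contradicts Lemma 3.4.

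**Case 2: $L$ is split.** Then $B=M_2(\mathbb Q)$. For $i\in I$, the point $\pi_i(t)$ tends to a cusp as $t\to0$ and as $t\to\infty$. The function $f$ has no zero or pole at a cusp, so $s(t)$ is constant for large $t$.

Repeat the construction with a second prime $q'$, obtaining $m'$, $\lambda'$ and $T'$. The numbers $\lambda,\lambda'$ are powers of $q,q'$, and we may take both greater than 1. Apply the computation above to $T_{mn}T'_{m'n'}\mathbf x$. For each $i$ there are now four fixed pairs of vertices, and we obtain
$$s(\lambda^n\lambda'^{\,n'})\,s(\lambda^n\lambda'^{\,-n'})=1\qquad(n,n'\ge1).$$
The first factor is constant for $n,n'\ge n_0$, if $n_0$ is large. So $s$ is constant on $\{\lambda^n\lambda'^{\,-n'}:n,n'\ge n_0\}$, which is dense in $\mathbb R_{>0}$. This again contradicts Lemma 3.4.

Theorem 2.1 is proved. ∎

## 4. Proofs of Theorem A and Corollary B

### Proof of Theorem A

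Let $h_0$ be the Hodge structure on $H_1(A,\mathbb Q)$, and let $h\in\mathcal H$ be its image under $M\to M^{\rm ad}=G$. The point $h$ is not CM, because $M$ is the Mumford–Tate group.

Let $Y'$ be the Shimura curve of Hodge type attached to $(M,h_0)$, at a sufficiently small level. It carries an abelian scheme $\mathcal A$, defined over a number field, whose fibre at $[h_0,1]$ is $A$. The map from $Y'$ to the Siegel moduli space is defined over $\overline{\mathbb Q}$ and has finite fibres. So $[h_0,1]$ is algebraic, and hence so is $[h,1]$.

An isogeny from $A$ to its complex conjugate gives an automorphism of $H_1(A,\mathbb Q)$ that conjugates $h_0(z)$ to $h_0(\bar z)$. This automorphism normalizes $M$ and so induces an automorphism of $G$.

Every automorphism of $G$ comes from a ring automorphism of $B$. Its restriction to $F$ fixes the unique split real place, so it is the identity. By Skolem–Noether the automorphism is inner. Thus $\bar h\in G(\mathbb Q)h$, and Theorem 2.1 supplies $U$ and $K$.

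Shrink the level of $Y'$ so that it maps to $X_U$. Over a number field, after inverting finitely many primes, this map extends to a finite flat map between smooth projective models. We may also assume that $\mathcal A$ extends over the complement of the closure of the cusps. CM points do not meet the cusps, by the integrality of singular moduli.

Theorem 2.1 gives infinitely many primes $v$ inert in $K$. For each there is a place $\mathfrak P\mid v$ of $\overline{\mathbb Q}$ at which some $y=[h,g]$, with $g\in\widehat B^1$, has the same reduction as a $K$-CM point $z$. Discard the finitely many $v$ above inverted primes.

The simply connected cover of $G$ maps to $M$. So $y$ lifts to $y'=[h_0,g]\in Y'$, and $\mathcal A_{y'}$ is isogenous to $A$. By finite flatness, $z$ has a lift $z'$ with the same reduction as $y'$. Therefore $A$ has good reduction at $\mathfrak P$, with the same Newton polygon as the CM abelian variety $\mathcal A_{z'}$.

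The Hodge cocharacter $\mu$ of $\mathcal A_{z'}$ factors through a maximal torus of $M$ lying above $K^\times/F^\times$. By the Shimura–Taniyama formula [T, Lemme 5], the slopes at $\mathfrak P$ are the weights of the average of $\mu$ over the decomposition group.

The cocharacter group of $K^\times/F^\times$ is a sum of copies of $\mathbb Z$ indexed by the embeddings of $F$. The adjoint component $\mu^{\rm ad}$ lies in the summand indexed by $\tau$. On that summand $\operatorname{Gal}(\overline{\mathbb Q}/F)$ acts through the quadratic character of $K/F$.

Since $v$ is inert in $K$, some element of the decomposition group sends $\mu^{\rm ad}$ to $-\mu^{\rm ad}$. The average of $\mu^{\rm ad}$ is therefore zero, and the average of $\mu$ equals that of $\mu_Z$. So $A$ is basic at $\mathfrak P$. ∎

### Proof of Corollary B

**Parts 1–3.** CM elliptic curves are covered by Deuring's theorem. In the other cases the Mumford–Tate group is $\mathrm{GL}_2$, the unit group of an indefinite quaternion algebra over $\mathbb Q$, or Mumford's group. Each has centre $\mathbb G_m$ and adjoint group of the required form.

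**Part 4.** Let $P$ be the primitive cohomology, twisted to weight zero, and let $A$ be its Kuga–Satake variety. By [D1, §6], $A$ is defined over a number field, and over a finite extension $C^+(P_\ell)$ embeds Galois-equivariantly in $\operatorname{End}H^1(A,\mathbb Q_\ell)$.

The transcendental part $T\subset P$ has rank three. So the Mumford–Tate group of $A$ is the unit group of the indefinite quaternion algebra $C^+(T)$. Complex conjugation on the surface induces an isometry of $P$ that reverses the orientation of the period plane. Hence $A$ is isogenous to its conjugate, and Theorem A applies.

At a good prime where $A$ is supersingular, the Frobenius eigenvalues on $\bigwedge^2P_\ell\subset C^+(P_\ell)$ are roots of unity. So are those on $P_\ell$, and the K3 surface is supersingular there.

**Part 5.** For CM forms this is classical. For a non-CM form, the centre of the geometric endomorphism algebra of the associated abelian variety over $\mathbb Q$ is generated by the numbers $a_p^2/\varepsilon(p)$. When this centre is $\mathbb Q$, the variety is geometrically isogenous to a power of an elliptic curve or of a quaternionic abelian surface [R, §5].

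Theorem A gives infinitely many supersingular primes $p$. At each of them,
$$a_p^2/(p\,\varepsilon(p))=2+\zeta+\zeta^{-1}$$
for a root of unity $\zeta$. Being rational, this number lies in $\{0,1,2,3,4\}$. If it is nonzero and $p\ge5$, then $a_p$ has $p$-adic valuation $1/2$, so $p$ ramifies in the coefficient field. This happens for only finitely many $p$.

**Part 6.** These two families are unitary Shimura curves, and the stated function of $t$ determines the curve up to isomorphism [LMPT, §2]. A non-CM member is therefore of Shimura-curve type, and under the hypothesis it is isomorphic to its conjugate. ∎

## 5. Proof of Theorem C

This section is independent of §§2–4, and its notation is new. The prime $\mathfrak p$ plays the role of the real place in Elkies's argument.

Let $j=j(E)$, viewed in $\mathbb Z_p$ through $\mathfrak p$. Let $m(X)\in\mathbb Q[X]$ be its monic minimal polynomial. Suppose the theorem is false. Then there is a finite set $S\supset\{2,p\}$ of primes such that, for every $r\notin S$:

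- $m\in\mathbb Z_r[X]$ and $m(1728)\in\mathbb Z_r^\times$;
- $m$ has no root in $\mathbb F_r$ that is a supersingular invariant.

Call a prime $\ell\notin S$ *suitable* if $\ell\equiv7\pmod 8$, the prime $p$ is inert in $K=\mathbb Q(\sqrt{-\ell})$, and every prime of $S\setminus\{p\}$ splits in $K$.

For suitable $\ell$ and $c\in\{1,4\}$, let $P_{c\ell}$ be the class polynomial of discriminant $-c\ell$. Its degree is odd. We use two facts from [E1].

- Modulo $\ell$, it is $X-1728$ times a square.
- As $\ell\to\infty$, its unique real root tends to $-\infty$ if $c=1$ and to $+\infty$ if $c=4$.

Let $v$ be a place of $\mathbb Q$ that does not split in $K$. The place of $K$ above $v$ splits completely in the ring class field, since it is complex or is generated by $\sqrt{-\ell}$ or by an odd rational prime. So the decomposition group at $v$ is generated by a reflection in the generalized dihedral Galois group.

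As the class number is odd, this reflection fixes exactly one root. Thus $P_{c\ell}$ has exactly one root $z_v(c\ell)$ in $\mathbb Q_v$, and its other roots form conjugate pairs in $K_v$. In particular, $z_\ell(c\ell)\equiv1728\pmod\ell$.

**Lemma 5.1.** *For fixed $c$, the parity of $v_p\big(m(z_p(c\ell))\big)$ is the same for all sufficiently large suitable $\ell$.*

*Proof.* Apply Hilbert reciprocity to $-\ell$ and the nonzero rational number
$$m(1728)\prod_{P_{c\ell}(z)=0}m(z).$$
At a nonsplit place, conjugate pairs of roots contribute local norms. Therefore
$$\prod_{v\text{ nonsplit in }K}\big(m(1728)\,m(z_v(c\ell)),\,-\ell\big)_v=1.$$

At an inert prime $r\notin S$, the root $z_r(c\ell)$ is supersingular modulo $r$ by Deuring's theorem. So both entries of the symbol are units, and the symbol is 1. At $\ell$, the first entry is congruent to the nonzero square $m(1728)^2$, so the symbol is 1. At $\infty$, the symbol is constant for large $\ell$.

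The only remaining place is $p$, where the symbol is $(-1)^{v_p(m(1728)\,m(z_p(c\ell)))}$. ∎

**Lemma 5.2.** *There is $c\in\{1,4\}$ with the following property. For every $y\in\mathbb Z_p$ sufficiently close to $j$ and every $n\ge1$, infinitely many suitable $\ell$ satisfy $z_p(c\ell)\equiv y\pmod{p^n}$.*

*Proof.* Let $E_0/\mathbb F_p$ be the reduction of $E$. Let $\mathcal O$ be its geometric endomorphism ring and $\Phi\in\mathcal O$ its Frobenius. Since $p\ge5$, we have $\Phi^2=-p$. Put $W=W(\overline{\mathbb F}_p)$.

Since $j\ne0,1728$, varying a Weierstrass coefficient shows that every $y$ near $j$ is the invariant of a lift $E_y/\mathbb Z_p$ of $E_0$.

*Local elements anticommuting with $\Phi$.* For $r\neq p$, the Tate module $T_rE_0$ is free of rank one over its multiplier order in the quadratic algebra $\mathbb Q_r[\Phi]$. Conjugation on that order gives $b_r\in\mathcal O_r=\operatorname{End}(T_rE_0)$ with
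$$b_r^2=1,\qquad b_r\Phi=-\Phi b_r.$$
Set $c=1$ if $b_2\equiv1\pmod{2\mathcal O_2}$, and $c=4$ otherwise. This choice does not depend on $y$.

By Honda's classification [H], the formal group of $E_y$ is isomorphic over $\mathbb Z_p$ to the formal group with logarithm
$$\sum_{k\ge0}(-1)^kX^{p^{2k}}/p^k.$$
Choose $\zeta\in W$ with $\zeta^{p-1}=-1$. Then $X\mapsto\zeta X$ is an automorphism of this formal group over $W$. Its reduction $b_p\in\mathcal O_p^\times$ anticommutes with $\Phi$, and $b_p^2=\zeta^2$ is a nonsquare in $\mathbb Z_p^\times$.

By Drinfeld's rigidity lemma and the Serre–Tate theorem [K, §1], there is $n'\ge1$ such that every $b\in\mathcal O$ with $b\equiv b_p\pmod{p^{n'}\mathcal O_p}$ lifts to an endomorphism of $E_y$ over $W/p^n$.

*A global element of prime norm.* Choose a nonzero $b_0\in\mathcal O\otimes\mathbb Q$ anticommuting with $\Phi$. Then $a=(b_rb_0^{-1})_r$ commutes with $\Phi$, so it is a finite idele of the imaginary quadratic field $\mathbb Q(\Phi)$.

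Put $N=8p^{n'}\prod_{r\in S}r$. Let $V$ be the open group of finite ideles of $\mathbb Q(\Phi)$ that lie in $\widehat{\mathcal O}^\times$ and are congruent to 1 modulo $N\widehat{\mathcal O}$.

By Dirichlet's theorem for ray classes, there are infinitely many degree-one primes $\mathfrak l$ of $\mathbb Q(\Phi)$, of norm $\ell\nmid N$, such that
$$\alpha=u\,\varpi_{\mathfrak l}\,a\in\mathbb Q(\Phi)^\times\quad\text{for some }u\in V.$$
Here $\varpi_{\mathfrak l}$ is a uniformizer at $\mathfrak l$, viewed as an idele.

The element $b=\alpha b_0$ lies in $\mathcal O$, has reduced norm $\ell$, and anticommutes with $\Phi$. Hence $b^2=-\ell$. Also $b\equiv b_r\pmod{N\mathcal O_r}$ for every $r\mid N$. Squaring these congruences shows that $\ell$ is suitable. The congruence at 2 shows that the order $R=\mathbb Q(b)\cap\mathcal O$ has discriminant $-c\ell$.

*The CM lift.* Since $p$ is inert in $R$, the curve $E_0\otimes\overline{\mathbb F}_p$ with its $R$-action has a unique deformation over $W$ and over each $W/p^n$ ([G, §2] and Serre–Tate). Call the deformation over $W$ $\widetilde E$. Its geometric endomorphism ring is $R$, so $j(\widetilde E)$ is a root of $P_{c\ell}$.

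The action of $R$ lifts to $E_y$ modulo $p^n$, because $b$ lifts and $p$ is odd. By uniqueness, $j(\widetilde E)\equiv y\pmod{p^n}$.

Finally, the conjugate of $\widetilde E$ by the Frobenius of $W$ is a deformation of $E_0$ to which $\Phi R\Phi^{-1}=R$ lifts. Uniqueness gives $j(\widetilde E)\in\mathbb Z_p$. Hence $j(\widetilde E)=z_p(c\ell)$. ∎

Since $j$ is a simple root of $m$, we have
$$v_p(m(y))=v_p(m'(j))+v_p(y-j)$$
for $y\ne j$ close to $j$. Both parities therefore occur arbitrarily close to $j$. By Lemma 5.2, each parity occurs for $v_p(m(z_p(c\ell)))$ with infinitely many suitable $\ell$. This contradicts Lemma 5.1 and proves Theorem C. ∎

## References

- [BFGR] N. Bruin, E. V. Flynn, J. González, V. Rotger, *On finiteness conjectures for endomorphism algebras of abelian surfaces*, Math. Proc. Cambridge Philos. Soc. 141 (2006).
- [BG] S. Baba, H. Granath, *Primes of superspecial reduction for QM abelian surfaces*, Bull. London Math. Soc. 40 (2008).
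- [Ca] H. Carayol, *Sur la mauvaise réduction des courbes de Shimura*, Compositio Math. 59 (1986).
- [Cha] F. Charles, *Exceptional isogenies between reductions of pairs of elliptic curves*, Duke Math. J. 167 (2018).
- [Ch1] F. Chen, *Infinitely many supersingular primes for some Mumford's abelian fourfolds*, arXiv:2511.06654.
- [Ch2] F. Chen, *Superspecial primes for QM abelian surfaces over real number fields*, arXiv:2511.07814.
- [D1] P. Deligne, *La conjecture de Weil pour les surfaces K3*, Invent. Math. 15 (1972).
- [D2] P. Deligne, *Variétés de Shimura*, Proc. Sympos. Pure Math. 33, part 2 (1979).
- [E1] N. Elkies, *The existence of infinitely many supersingular primes for every elliptic curve over $\mathbb Q$*, Invent. Math. 89 (1987).
- [E2] N. Elkies, *Supersingular primes for elliptic curves over real number fields*, Compositio Math. 72 (1989).
- [E3] N. Elkies, *On elliptic $K$-curves*, in Modular Curves and Abelian Varieties, Progr. Math. 224 (2004).
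- [G] B. Gross, *On canonical and quasi-canonical liftings*, Invent. Math. 84 (1986).
- [H] T. Honda, *On the theory of commutative formal groups*, J. Math. Soc. Japan 22 (1970).
- [J] D. Jao, *Supersingular primes for points on $X_0(p)/w_p$*, arXiv:math/0408065.
- [K] N. Katz, *Serre–Tate local moduli*, Lecture Notes in Math. 868 (1981).
- [KMRX] A. J. Kumar, S. Mondal, E. Ross, H. Xue, *Only finitely many modular Jacobians are supersingular modulo a given prime*, arXiv:2609.17819.
- [LMPT] W. Li, E. Mantovan, R. Pries, Y. Tang, *Infinitely many primes of basic reduction for some abelian fourfolds*, arXiv:2511.05322.
- [MS] J. S. Milne, K.-y. Shih, *The action of complex conjugation on a Shimura variety*, Ann. of Math. 113 (1981).
- [Mu] D. Mumford, *A note of Shimura's paper "Discontinuous groups and abelian varieties"*, Math. Ann. 181 (1969).
- [R] K. Ribet, *Twists of modular forms and endomorphisms of abelian varieties*, Math. Ann. 253 (1980).
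- [Sa] M. Sadykov, *Two results in the arithmetic of Shimura curves*, Ph.D. thesis (2004).
- [Sh] G. Shimura, *On the real points of an arithmetic quotient of a bounded symmetric domain*, Math. Ann. 215 (1975).
- [T] J. Tate, *Classes d'isogénie des variétés abéliennes sur un corps fini*, Séminaire Bourbaki, exposé 352 (1968).
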